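\documentclass[10pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\TP}{\bar\partial}
\newcommand{\ul}{\underline}
\newcommand{\ka}{\kappa}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathbf X}
\newcommand{\sE}{\mathsf E}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ls}{\lesssim}
\newcommand{\ddt}{\frac{d}{dt}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
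\title{\bf The Sharp Sobolev Threshold for Compressible Gravity Water Waves with Vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the Sobolev regularity needed to solve the 3D compressible Euler equations for a liquid with a free surface, under gravity and without surface tension. If the velocity, the enthalpy and the surface belong to $H^3$, and the compatibility and Rayleigh--Taylor sign conditions hold, then the problem is locally well-posed in the sense of Hadamard. The same holds for a bounded liquid body. The exponent $3$ is optimal: for every $s\in(5/2,3)$ there are arbitrarily small $H^s$ data, with a flat surface and compatible to all orders, which have no $H^s$ solution on any time interval. The obstruction is a parametric resonance between focusing sound waves and short surface waves.
\end{abstract}

\setcounter{tocdepth}{1}
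\tableofcontents

\section{Introduction}

We consider an isentropic liquid in the domain $\Omega_t=\{x=(\bar x,x_3)\in\R^3:x_3<\eta(t,\bar x)\}$, with free surface $\Gamma_t=\p\Omega_t$. Its velocity $v$ and enthalpy $h$ solve
\begin{equation}\label{ww}
\begin{cases}
D_tv=-\nabla h-ge_3,\qquad D_te(h)+\dive v=0&\text{in }\Omega_t,\\
h=0,\qquad \p_t\eta=v\cdot N&\text{on }\Gamma_t.
\end{cases}
\end{equation}
Here $D_t=\p_t+v\cdot\nabla$, $N=(-\bar\nabla\eta,1)$, $g>0$, and $e(h)$ is the logarithm of the density. The flow may have vorticity.

\paragraph*{Equation of state}
The squared sound speed is $\ka(h)=1/e'(h)$. We assume that $\ka$ is smooth on $\R$, that it is bounded together with each of its derivatives, and that $\inf\ka>0$. In terms of the deviation $q=h+gx_3$ from the hydrostatic enthalpy, \eqref{ww} reads
\begin{equation}\label{wq}
D_tv+\nabla q=0,\quad D_tq+\ka\dive v=gv_3\ \text{ in }\Omega_t,\qquad q=g\eta,\quad\p_t\eta=v\cdot N\ \text{ on }\Gamma_t.
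\end{equation}
A \emph{state} is a triple $U=(v,q,\eta)$, and $U=0$ is the liquid at rest. We set
\[
\|U\|_s=\|(v,q)\|_{H^s(\Omega)}+\|\eta\|_{H^s(\R^2)}.
\]

\paragraph*{Rayleigh--Taylor sign condition}
The Taylor coefficient is $a=-\p_3h|_\Gamma$, so that $-\nabla h=aN$ on $\Gamma$. The sign condition is $a\ge c_0>0$.

\paragraph*{Compatibility conditions}
Let $h^{[j]}$ denote $D_t^jh$, expressed through the equations in terms of spatial derivatives of $(v,q)$. We write $\XX^s$ for the set of states with $\|U\|_s<\infty$ and
\[
h^{[j]}=0\ \text{ on }\Gamma\qquad\text{for }0\le j<s-\tfrac12 .
\]
For $s=3$ these conditions are $h=\dive v=\Delta h+\operatorname{tr}(\nabla v)^2=0$ on $\Gamma$. We say that $U_n\to U$ in $\XX^s$ if $\eta_n\to\eta$ in $H^s(\R^2)$ and some extensions of $(v_n,q_n)$ converge in $H^s(\R^3)$ to an extension of $(v,q)$.

\subsection{History and background}

Smooth solutions for a compressible liquid were first constructed by Lindblad \cite{Lin} in a bounded domain and by Trakhinin \cite{Tra} below a graph, in both cases by Nash--Moser iteration. Constructions in bounded domains that avoid this iteration are given in \cite{CHS,GLL}. For \eqref{ww}, C.~Luo \cite{Luo} proved a priori estimates. C.~Luo and J.~Zhang \cite{LZ} then proved local well-posedness with four derivatives of the velocity, the enthalpy and the surface in $L^2$, together with a stability estimate at the $H^2$ level.

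For an incompressible liquid the problem is well-posed in $H^s$ for all $s>5/2$, by Wang--Zhang--Zhao--Zheng \cite{WZZZ} and Ifrim--Pineau--Tataru--Taylor \cite{IPTT}. This is also the classical range for the compressible equations in $\R^3$ \cite{Kato}. To our knowledge, the lowest regularity reached so far for a compressible liquid is that of T.~Luo and R.~Zhang \cite{LR}. They prove Hadamard well-posedness in a bounded domain in the hybrid class
\begin{equation}\label{hybrid}
v,\ \Gamma\in H^s,\qquad h\in H^{s+1/2},\qquad \dive v\in H^{s-1/2},\qquad s>3,
\end{equation}
and they leave the optimal threshold open. The extra half derivative in \eqref{hybrid} provides a pointwise bound for $D_ta$.

\subsection{The main results}

\begin{defn}
A \emph{Lipschitz solution} on $[0,T]$ is a solution of \eqref{wq} such that $v,q,\eta$ are bounded and Lipschitz in $(t,x)$, and $\sup_t\|U\|_0<\infty$. The sum of these $W^{1,\infty}$ norms is denoted by $\|U\|_{\rm Lip}$.
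\end{defn}

Every solution that is bounded in $H^s$ for some $s>5/2$ is a Lipschitz solution.

\begin{thm}[Well-posedness]\label{main}
Let $s\ge3$ with $s-\frac12\notin\mathbb N$. Suppose that $U_0\in\XX^s$ satisfies $\|U_0\|_3\le M_0$ and $a\ge c_0>0$. There is $T>0$, depending only on $M_0$ and $c_0$, such that the following hold.
\begin{itemize}
\item[A.] There is a solution $U\in C([0,T];\XX^s)$ with $U(0)=U_0$, $a\ge c_0/2$ and $\sup_t\|U\|_3\le C(M_0,c_0)$.
\item[B.] It is the only Lipschitz solution with this datum.
\item[C.] The map $U_0\mapsto U$ is continuous from this set of data to $C([0,T];\XX^s)$.
\end{itemize}
\end{thm}

\begin{thm}[Non-existence]\label{ill}
Let $5/2<s<3$ and $\epsilon>0$. There is a smooth state $U_0$ with $\|U_0\|_s\le\epsilon$ and $\eta_0=0$, which vanishes in a neighborhood of the surface, such that for no $T>0$ does \eqref{wq} have a Lipschitz solution with datum $U_0$ and $\eta\in L^\infty(0,T;H^s)$.
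\end{thm}

The datum in Theorem \ref{ill} is compatible to all orders and has $a=g$. The theorem holds for every equation of state as above. Theorem \ref{main} also applies to bounded domains.

\begin{cor}\label{bdd}
Let $s$ be as in Theorem \ref{main} and let $g=0$. Let $\Omega_0$ be a bounded domain whose boundary is locally the graph of an $H^s$ function. Suppose that $(v_0,h_0)\in H^s(\Omega_0)$ satisfies the compatibility conditions for $j<s-\frac12$, and that the outer normal derivative of $h_0$ is negative. Then the free boundary problem has a unique solution in $C([0,T];H^s)$ for some $T>0$. If data converge in $H^s$ to such a datum, the solutions converge in $C([0,T];H^s)$ on a common time interval. Here boundaries are compared as graphs in a fixed finite atlas.
\end{cor}

\subsection{Comparison with existing results}

Theorem \ref{main} lowers the regularity in \cite{LZ} by one derivative and gives continuous dependence in the norm of the data. Our normalization at infinity is slightly different, in that we require $h_0+gx_3\in L^2$. Every class \eqref{hybrid} is strictly contained in $H^3$. Compared with \cite{LR}, Corollary \ref{bdd} needs more than half a derivative less on $h$ and $\dive v$, and it includes the endpoint for $v$ and $\Gamma$.

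Theorem \ref{ill} shows that the natural conjecture, well-posedness in $H^s$ for all $s>5/2$, is false. We do not decide whether the hybrid class \eqref{hybrid} is well-posed for $5/2<s\le3$.

\paragraph*{List of notations}
\begin{itemize}
\item $\|\cdot\|_\sigma$ and $|\cdot|_\sigma$ are the norms of $H^\sigma(\Omega_t)$ and $H^\sigma(\R^2)$, and $\langle\cdot,\cdot\rangle$ is the $L^2(\R^2)$ pairing. The subscript $\infty$ means $L^\infty$. We write $O_\sigma(A)$ for a function $f$ with $|f|_\sigma\ls A$.
\item $\ul f(\bar x)=f(\bar x,\eta)$ is the trace, $\bar v=(v_1,v_2)$, and $\TP_1,\TP_2$ are the derivatives on $\R^2$. On functions of $(t,\bar x)$ we set $D_t=\p_t+\ul{\bar v}\cdot\bar\nabla$, so that $D_t\ul f=\ul{D_tf}$.
\item $\tau_i=e_i+\TP_i\eta\,e_3$. For $\alpha=(i_1,\dots,i_j)\in\{1,2\}^j$ we put $|\alpha|=j$ and $\Pi^\alpha f=\ul{\nabla^jf}(\tau_{i_1},\dots,\tau_{i_j})$.
\item $\sP_j$, $j\ge0$, are the Littlewood--Paley projections. The cutoff $\chi\in C_c^\infty(-1,1)$ satisfies $0\le\chi\le1$ and equals $1$ near $0$.
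\end{itemize}

\section{Strategy of the proof and auxiliary results}\label{aux}

\subsection{An overview}

This subsection is only motivation. A surface wave of wavelength $\mu^{-2}$ obeys $D_t^2u+\mu^2au\approx0$. A sound wave of frequency $2\mu$ and unit $H^3$ norm, focused on the surface, makes $a$ oscillate at frequency $2\mu$ with amplitude $\mu^{-1}$. By the theory of Mathieu's equation, this produces a growth rate of order one. Below $H^3$ the rate is therefore unbounded. This is Faraday's instability \cite{BU}, driven here by the liquid itself. Resonance of this kind also underlies the linear counterexamples of \cite{CDS}.

At the $H^3$ level we cannot bound $D_ta$ pointwise, and the curvature may be unbounded. We proceed in three steps.
\begin{enumerate}
\item Since $h$ solves a wave equation with Dirichlet data, $a$ has two space-time derivatives in $L^2$. This is hidden regularity in the sense of \cite{LLT}; it was used for a free boundary problem in \cite{MSW}.
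\item We reduce the surface dynamics to a closed system on $\R^2$. The tangential projections of Christodoulou--Lindblad \cite{CL} are applied only after taking traces, so they are never commuted with the interior equations.
\item We estimate this system with a corrected energy of the type introduced by Tarama \cite{Tar}.
\end{enumerate}
Rough solutions are then limits of smooth ones. As in \cite{IPTT,LR}, we combine an $L^2$ distance with frequency envelopes, and as in \cite{LR} the regularization must restore the compatibility conditions.

\subsection{Product estimates}

A state is \emph{regular} if it is smooth up to the boundary, compactly supported, and compatible to all orders. A solution is regular if it is smooth and takes values in regular states, with supports in a fixed compact set. Unless stated otherwise, in Sections \ref{aux}--\ref{apriori} $U$ is a regular solution on $[0,T]$, $T\le1$, with
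\begin{equation}\label{H}
\sup_t\|U\|_3\le M,\qquad a\ge c_0/2 .
\end{equation}
Implicit constants depend on $M$, $c_0$ and the number of derivatives. In estimates at a fixed time they depend only on the norm at that time. Auxiliary functions are smooth, with all derivatives in $L^2$.

We use Stein's extension operator, interpolation, and the trace estimate $|\ul f|_{\sigma-1/2}\ls\|f\|_\sigma$ for $1\le\sigma\le3$. On $\R^2$, functions in $H^{3/2}$ are multipliers of $H^\sigma$ for $|\sigma|\le3/2$, and
\[
|f_1f_2|_0\ls|f_1|_{1/2}|f_2|_{1/2},\qquad|f_1f_2|_{1/2}\ls|f_1|_{3/4}|f_2|_{3/4}.
\]

Let $\PP_n$ be the set of finite sums of terms $F(h)\p^{\gamma_1}w_1\cdots\p^{\gamma_l}w_l$. Here $l\ge1$, each $w_i$ is a component of $(v,q)$, $|\gamma_i|\ge1$, $\sum(|\gamma_i|-1)\le n-1$, and $F\in C_b^\infty$. We put $\PP_0=\{0\}$. Moser's inequality gives
\begin{equation}\label{moser}
\|P\|_j\le C(\|\nabla(v,q)\|_\infty,|\bar\nabla\eta|_\infty)\,\|U\|_{n+j},\qquad P\in\PP_n,\quad j\in\mathbb N_0 .
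\end{equation}
By \eqref{wq}, both $\nabla$ and $D_t$ map $\PP_n$ to $\PP_{n+1}$, and $[D_t,\nabla]$ maps $\PP_n$ to $\PP_{n+1}$. Induction on $j$ gives $h^{[j]}\in\PP_j$ for $j\ge1$, and
\begin{equation}\label{hj}
h^{[2i]}-\ka^i\Delta^iq\in\PP_{2i-1}\quad(i\ge1),\qquad h^{[2i+1]}+\ka^{i+1}\Delta^i\dive v\in\PP_{2i}\quad(i\ge0).
\end{equation}
Hence, with $\Box=D_t^2-\ka\Delta$,
\begin{equation}\label{box}
\Box\,\p^\gamma h^{[i]}\in\PP_{|\gamma|+i+1}.
\end{equation}

For $m\ge1$, let $B_m$ denote any sum of terms $p(\bar\nabla\eta)\prod_i\TP^{\beta_i}\bar\nabla\eta$, where $p$ is a polynomial, $|\beta_i|\ge1$ and $\sum|\beta_i|=m$. Then $|B_m|_j\ls|\eta|_{m+j+1}$. The chain rule gives
\begin{equation}\label{chain}
\TP^\alpha\ul f=\Pi^\alpha f+\sum_{n=1}^{|\alpha|-1}B_{|\alpha|-n}\ul{\nabla^nf},
\end{equation}
and the term with $n=1$ is $\TP^\alpha\eta\,\ul{\p_3f}$.

\begin{lem}\label{prod}
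Let $k\ge3$ and $|\alpha|=k-1$. Then
\begin{itemize}
\item[(a)] $|\Pi^\beta h^{[i]}|_0\ls\|U\|_k$ if $|\beta|+i=k$;
\item[(b)] $|\Pi^\beta h^{[i]}|_{1/2}\ls\|U\|_{k-1}^{1/2}\|U\|_k^{1/2}$ if $|\beta|+i=k-1$;
\item[(c)] $|\Pi^\alpha q-a\TP^\alpha\eta|_{3/2}+|\ul{\nabla^{k-1}q}|_1\ls\|U\|_k+|\ul{\nabla^kq}|_0$;
\item[(d)] $|D_t\TP^\alpha\eta-N\cdot\Pi^\alpha v|_1\ls\|U\|_k$.
\end{itemize}
For $k=3$ the constant in (b) depends only on $|\eta|_3$.
\end{lem}
\begin{proof}
Let $P_n\in\PP_n$. If $m,n\ge2$, interpolation gives
\begin{align*}
|B_m\ul{P_n}|_{1/2}&\ls|B_m|_{3/4}|\ul{P_n}|_{3/4}\ls|B_m|_0|\ul{P_n}|_{3/2}+|B_m|_1|\ul{P_n}|_{1/2}\\
&\ls\|U\|_{m+1}\|U\|_{n+2}+\|U\|_{m+2}\|U\|_{n+1}\ls\|U\|_{m+n}.
\end{align*}
The last step holds because all four indices lie in $[3,m+n]$. In the remaining cases we have
\[
|B_1\ul{P_n}|_0\ls|\ul{P_n}|_{1/2},\qquad|B_1\ul{P_n}|_{1/2}\ls|\ul{P_n}|_1,\qquad|B_m\ul{P_1}|_\sigma\ls|B_m|_\sigma\quad(0\le\sigma\le1).
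\]
Since $\ul{h^{[i]}}=0$, \eqref{chain} expresses $\Pi^\beta h^{[i]}$ as a sum of terms $B_m\ul{P_n}$ with $m+n=|\beta|+i$, plus $g\TP^\beta\eta$ if $i=0$ and $|\beta|\ge2$. This gives (a) and (b). For $k=3$ the only nonzero quantity in (b) is $(g-\ul{\p_3q})\TP^2\eta$, to which we apply the estimate for $B_1$.

For (c), the bound on $\ul{\nabla^{k-1}q}$ is the chain rule. Moreover $\Pi^\alpha q-a\TP^\alpha\eta=\sum_{n=2}^{k-2}B_{k-1-n}\ul{\nabla^nq}$. Its gradient has the form $\sum_{n=2}^{k-1}B_{k-n}\ul{\nabla^nq}$, and we estimate both in $H^{1/2}$ as above.

For (d), apply $\TP^\alpha$ to $\p_t\eta=\ul v\cdot N$. The difference in (d) is a sum of terms $B_m\ul{\nabla^nv}$ with $m,n\ge1$ and $m+n=k-1$. We estimate it and its gradient in $L^2$.
\end{proof}

\subsection{Elliptic estimates}

For vector fields $X,Y$, write $Y=Y_i\tau_i+(N\cdot Y)e_3$, summing over $i=1,2$. Since $\dive X=\TP_i\ul X_i+N\cdot\p_3X$ on $\Gamma$, we have
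\begin{equation}\label{alg}
N\cdot(Y\cdot\nabla X-Y\dive X)=Y_i\,N\cdot\TP_i\ul X-(N\cdot Y)\,\TP_i\ul X_i\qquad\text{on }\Gamma.
\end{equation}
Let $\sK$ be the inverse of $1-\Delta$ in $\Omega$ with zero Dirichlet data. The next lemma is a version of the estimates of \cite{CL} that allows unbounded curvature.

\begin{lem}\label{ell}
For $j\ge2$, with constants depending only on $j$ and $|\eta|_3$,
\begin{align}
\|X\|_j&\ls\|\dive X\|_{j-1}+\|\curl X\|_{j-1}+\sum_{|\beta|=j-1}|N\cdot\Pi^\beta X|_{1/2}+\|X\|_{j-1},\label{e1}\\
\|f\|_j&\ls\|\Delta f\|_{j-2}+\sum_{|\beta|=j-1}|\Pi^\beta f|_{1/2}+\|f\|_{j-1}.\label{e2}
\end{align}
Moreover $\|\sK f\|_{m+2}\ls\|f\|_m$ for $m=-1,0,1$.
\end{lem}
\begin{proof}
Let $\nu=N\cdot\ul Y$. Integration by parts and \eqref{alg} give
\[
\|\nabla Y\|_0^2=\|\dive Y\|_0^2+\|\curl Y\|_0^2+\int_{\R^2}\big(2\ul Y_i\TP_i\nu+\ul Y_i\ul Y_l\TP_i\TP_l\eta\big).
\]
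The last term is $\ls|\TP^2\eta|_{L^4}|\ul Y|_{L^4}|\ul Y|_0\ls\|Y\|_1^{3/2}\|Y\|_0^{1/2}$. The first boundary term is $\ls\|Y\|_1|\nu|_{1/2}$. Alternatively, write $\ul Y_i=Y_i^\top-\nu|N|^{-2}\TP_i\eta$, where $Y^\top$ is the tangential part, and integrate the term containing $\TP_i(\nu^2)$ by parts. Thus
\begin{equation}\label{gaff}
\|Y\|_1\ls\|\dive Y\|_0+\|\curl Y\|_0+\|Y\|_0+\min\Big(|N\cdot\ul Y|_{1/2},\sum_i|\tau_i\cdot\ul Y|_{1/2}\Big).
\end{equation}

Extend $\tau_i$ independently of $x_3$, and note that $\|\TP^2\eta\,F\|_0\ls\|F\|_{1/2}$. Apply \eqref{gaff}, successively for $l=0,\dots,j-1$, to the fields
\[
Y=\nabla^{j-1-l}\p^\gamma X(\tau_{i_1},\dots,\tau_{i_{j-1-l}}),\qquad|\gamma|=l.
\]
Their divergence and curl are controlled by those of $X$, up to $\|X\|_{j-1/2}$. For $l=0$ use the normal trace. For $l\ge1$ use the tangential trace: up to derivatives of $\curl X$, $\tau_i\cdot Y$ is a component of a field already estimated at step $l-1$. Interpolation gives \eqref{e1}. The same argument for $X=\nabla f$, starting from the tangential trace, gives \eqref{e2}.

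The bound for $\sK$ is variational if $m=-1$. The other two follow from \eqref{e2}. Indeed, if $\ul p=0$ then $\Pi^\beta p=0$ for $|\beta|=1$, while for $|\beta|=2$ we have $|\Pi^\beta p|_{1/2}=|\TP^\beta\eta\,\ul{\p_3p}|_{1/2}\ls\|p\|_{5/2}$.
\end{proof}

\subsection{The Dirichlet--Neumann operator}

Let $\HH f\in H^1(\Omega)$ solve $(1-\Delta)\HH f=0$ with trace $f$, and set $Gf=N\cdot\ul{\nabla\HH f}$. Then $G$ is symmetric and $\langle Gf,f\rangle=\|\HH f\|_1^2\approx|f|_{1/2}^2$, with constants depending only on $|\bar\nabla\eta|_\infty$. Differentiating $\|\HH f\|_1^2$ along the flow gives
\begin{equation}\label{Gt}
\ddt\langle Gf,f\rangle=2\langle Gf,D_tf\rangle+O(|f|_{1/2}^2).
\end{equation}

\begin{lem}\label{DN}
We have $|Gf|_{\sigma-1}\ls|f|_\sigma$ for $0\le\sigma\le3/2$. For $b\in H^2$, $c\in\R$, $0\le\sigma\le1$ and $m\in\{0,1\}$,
\[
|[G,b]f|_{\sigma-1/2}\ls|b|_2|f|_\sigma,\qquad\sum_j2^{(2m-1)j}\big|[\sP_j,(c+b)G]f\big|_0^2\ls(|c|+|b|_2)^2|f|_m^2 .
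\]
\end{lem}
\begin{proof}
We use three facts from Alazard--Burq--Zuily \cite[Section 2 and Proposition 3.13]{ABZ}.
\begin{itemize}
\item Let $G_0$ be the Dirichlet--Neumann operator of $\Delta$, and let $T_{\mathfrak s}$ be the paradifferential operator with symbol $\mathfrak s=(|N|^2|\xi|^2-(\xi\cdot\bar\nabla\eta)^2)^{1/2}$. Then $G_0-T_{\mathfrak s}:H^\sigma\to H^{\sigma-1/2}$ for $\frac12\le\sigma\le2$, with norm at most $C(|\eta|_3)$.
\item For symbols that are $C^{1/2}$ in $\bar x$, the symbolic calculus for products and adjoints gains half a derivative.
\item $b-T_b:H^\sigma\to H^{\sigma+1/2}$ for $|\sigma|\le1$, with norm $\ls|b|_2$.
\end{itemize}
The difference $p$ between $\HH f$ and the harmonic extension of $f$ satisfies $\ul p=0$ and $\|\Delta p\|_0+\|\nabla p\|_0\ls|f|_{1/2}$. Cutting $p$ off at a finite depth and using Lemma \ref{ell}, we see that $G-G_0$ is bounded on $H^{1/2}$. This gives the first claim for $\sigma\ge\frac12$, and symmetry gives the rest of it. It also shows that $R=G-T_{\mathfrak s}$ maps $H^\sigma$ to $H^{\sigma-1/2}$ for $\frac12\le\sigma\le1$. By duality and interpolation the same holds for $0\le\sigma\le1$. The commutator bound now follows from
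\[
[G,b]=G(b-T_b)-(b-T_b)G+[R,T_b]+[T_{\mathfrak s},T_b].
\]
Similarly $(c+b)G=T_{(c+b)\mathfrak s}+R'$, where $R'$ has the mapping properties of $R$. We estimate $\sP_jR'f$ with $\sigma=m$, and $R'\sP_jf$ with $\sigma=\frac12$. Finally, $[\sP_j,T_{(c+b)\mathfrak s}]$ is of order $\frac12$ uniformly in $j$ and acts only on frequencies comparable to $2^j$.
\end{proof}

\section{Estimates for the linearized system}\label{linear}

\subsection{Reduction to the boundary}

\begin{lem}\label{red}
Let $m\in\{0,1\}$ and suppose that
\begin{equation}\label{lin}
D_tV+\nabla Q=F,\qquad D_t(Q/\ka)+\dive V=f\qquad\text{in }\Omega_t.
\end{equation}
Set $S=\|(V,Q,F,f)\|_m$ and
\[
W=N\cdot\ul{(V+\nabla\sK\dive V)},\qquad r=N\cdot\ul{\nabla\sK(Q/\ka)}.
\]
Then $|W|_{m-1/2}\ls\|V\|_m$, $|r|_{m+1/2}\ls\|Q\|_m$, and
\begin{equation}\label{redeq}
N\cdot\ul V=W+D_tr+O_{m+1/2}(S),\qquad D_tW=-G\ul Q+O_{m-1/2}(S).
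\end{equation}
\end{lem}
\begin{proof}
Let $p=\sK\dive V$, $Y=V+\nabla p$ and $\phi=\sK(Q/\ka)$. Then $\dive Y=p$. The bounds on $W$ and $r$ follow from Lemma \ref{ell} and the normal trace estimate $|N\cdot\ul Y|_{m-1/2}\ls\|Y\|_m+\|\dive Y\|_0$.

Since $D_t\phi$ vanishes on $\Gamma$, commuting $D_t$ with $\Delta$ gives
\[
D_t\phi+p=\sK\big(f-2\nabla v:\nabla^2\phi-\Delta v\cdot\nabla\phi\big).
\]
As $v\in H^3$ and $\|\phi\|_{m+2}\ls S$, the argument of $\sK$ is bounded in $H^m$ by $CS$. Also $D_tr-N\cdot\ul{\nabla D_t\phi}$ is a sum of products of $\ul{\nabla v}$, $\ul{\nabla\phi}$ and polynomials in $\bar\nabla\eta$. This proves the first identity.

For the second, let $\mathcal LY=D_tY-Y\cdot\nabla v+Y\dive v$. We use \eqref{alg} and $D_t\TP_i\eta=N\cdot\TP_i\ul v$ to find
\[
\dive\mathcal LY=D_tp+p\dive v,\qquad N\cdot\ul{\mathcal LY}=D_tW+W\,\TP_i\ul v_i .
\]
By \eqref{lin}, $\mathcal LY=F_1-\nabla(Q-D_tp)$ with $\|F_1\|_m\ls S$. Put $\pi=Q-D_tp-\HH\ul Q$ and $Z=\mathcal LY+\nabla\HH\ul Q=F_1-\nabla\pi$. Then $\ul\pi=0$ and $\dive Z=Q-\pi+p\dive v$. Hence $\pi=\sK(Q+p\dive v-\dive F_1)$, and so $\|Z\|_m+\|\dive Z\|_0\ls S$. We conclude because $D_tW+G\ul Q=N\cdot\ul Z-W\TP_i\ul v_i$.
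\end{proof}

\subsection{The energy estimate on the boundary}

Let $\fa(t,\bar x)$ be a coefficient such that
\begin{equation}\label{coef}
\frac{c_0}2\le\fa\le c_1,\qquad|\p_{t,\bar x}\fa|_{L^4}\ls1,\qquad\int_0^T\fb^2\,dt\ls1,\qquad\text{where }\ \fb=1+|\fa-g|_2+|\p_t\fa|_1+|\p_t^2\fa|_0 .
\end{equation}

\begin{lem}\label{osc}
Let $m\in\{0,1\}$ and suppose that $D_tu=W+f_1$ and $D_tW+\fa Gu=f_2$. Then $y=|u|_m+|W|_{m-1/2}$ satisfies
\[
y(t)\le C_0\,y(0)+C\int_0^t\big(\fb\,y+|f_1|_m+|f_2|_{m-1/2}\big),
\]
where $C_0$ depends only on $c_0$, $c_1$ and $\sup_t|\bar\nabla\eta|_\infty$.
\end{lem}
\begin{proof}
Let $u_j=\sP_ju$ and $W_j=\sP_jW$. We smooth the coefficient at the scale $2^{-j/2}$ by setting $\fa_j=e^{2^{-j}\bar\Delta}\fa$ and $\varrho=\fa_j^{-1/4}$. Then $c_0/2\le\fa_j\le c_1$. By the standard bounds for the heat kernel on $\R^2$,
\begin{equation}\label{rho}
|\fa-\fa_j|_\infty\ls2^{-j/2}\fb,\qquad|\p_{t,\bar x}\varrho|_\infty\ls2^{j/4},\qquad|D_t^2\varrho|_\infty\ls2^{j/2}\fb,\qquad|\varrho^{-1}-g^{1/4}|_2\ls\fb .
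\end{equation}
The localized equations are $D_tu_j=W_j+f_{1j}$ and $D_tW_j+\fa_jGu_j=f_{2j}$, with
\begin{align*}
f_{1j}&=\sP_jf_1-[\sP_j,\ul{\bar v}\cdot\bar\nabla]u,\\
f_{2j}&=\sP_jf_2-[\sP_j,\ul{\bar v}\cdot\bar\nabla]W-[\sP_j,\fa G]u-(\fa-\fa_j)Gu_j .
\end{align*}
For $-1<\sigma<2$ one has $\sum_j2^{2\sigma j}|[\sP_j,\ul{\bar v}\cdot\bar\nabla]f|_0^2\ls|\ul v|_{5/2}^2|f|_\sigma^2$ \cite[Lemma 2.100]{BCD}. Together with Lemma \ref{DN} and \eqref{rho}, this gives
\begin{equation}\label{src}
\big\|2^{mj}|f_{1j}|_0+2^{(m-1/2)j}|f_{2j}|_0\big\|_{\ell^2_j}\ls\fb\,y+|f_1|_m+|f_2|_{m-1/2}.
\end{equation}

Define
\[
\tilde u=u_j/\varrho,\qquad\tilde W=\varrho W_j-(D_t\varrho)u_j,\qquad E_j=|\tilde W|_0^2+\langle G\tilde u,\tilde u\rangle .
\]
Apply the inequality $|bf|_{1/2}\le C|b|_\infty|f|_{1/2}+C|b|_\infty^{1/2}|\bar\nabla b|_\infty^{1/2}|f|_0$ with $b=\varrho^{\pm1}$. By \eqref{rho}, there is $j_0=j_0(M,c_0)$ such that
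\[
E_j\approx|W_j|_0^2+2^j|u_j|_0^2\qquad\text{for }j\ge j_0,
\]
with constants depending only on $c_0,c_1,|\bar\nabla\eta|_\infty$. A direct computation gives
\begin{align*}
D_t\tilde u&=\varrho^{-2}\tilde W+f_{1j}/\varrho,\\
D_t\tilde W&=-\varrho^{-2}G\tilde u+\varrho^{-2}[G,\varrho^{-1}]u_j-(D_t^2\varrho)u_j+\varrho f_{2j}-(D_t\varrho)f_{1j}.
\end{align*}
When we differentiate $E_j$ using \eqref{Gt}, the two terms $\langle\varrho^{-2}\tilde W,G\tilde u\rangle$ cancel. By Lemma \ref{DN}, $|G\tilde u|_0\ls2^j|u_j|_0$ and $|[G,\varrho^{-1}]u_j|_0\ls\fb\,2^{j/2}|u_j|_0$. Therefore
\[
\ddt E_j\ls\fb E_j+E_j^{1/2}\big(2^{j/2}|f_{1j}|_0+|f_{2j}|_0\big),\qquad j\ge j_0 .
\]
For $j<j_0$, the equations bound $|\p_tu_j|_0+|\p_tW_j|_0$ directly by the right side of \eqref{src}. We integrate in time, multiply by $2^{(m-1/2)j}$, and take the $\ell^2$ norm.
\end{proof}

\section{A priori estimates}\label{apriori}

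For an integer $k\ge3$, let $\MM_k=\sup_{[0,T]}\|U\|_k$.

\subsection{Estimates for the Taylor coefficient}

\begin{lem}\label{hidden}
For $0\le i\le k-1$ we have $\int_0^T|\ul{\nabla^{k-i}h^{[i]}}|_0^2\,dt\ls\MM_k^2$. In particular $\fa=a$ satisfies \eqref{coef}.
\end{lem}
\begin{proof}
For any $F$, multiply $\ka^{-1}\Box F$ by $\p_3F$ and integrate by parts. On $\Gamma$ we have $\nabla F=(\bar\nabla\ul F,0)+N\p_3F$, so the boundary integrand is a constant multiple of $\ka^{-1}|D_tF|^2+|N|^2|\p_3F|^2-|\bar\nabla\ul F|^2$. Thus
\begin{equation}\label{rellich}
\int_0^T|\ul{\p_3F}|_0^2\le\int_0^T|\bar\nabla\ul F|_0^2+C\sup_t\big(\|D_tF\|_0+\|\nabla F\|_0+\|\Box F\|_0\big)^2 .
\end{equation}

Fix $\varepsilon>0$. Since $\bar\nabla\eta$ is bounded in $C^{1/2}$, mollifying in $\bar x$ gives fields $\tau_1^\varepsilon,\tau_2^\varepsilon$ with $|\tau^\varepsilon-\tau|\le\varepsilon$. Their space-time derivatives of order at most two are bounded by $C(M,\varepsilon)$, because $\p_t\eta$ and $\p_t^2\eta$ are bounded in $L^2$.

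Let $n=k-i$. Let $X_l$ be the sum of the $L^2([0,T]\times\R^2)$ norms of the components of $\ul{\nabla^nh^{[i]}}$ with $l$ arguments equal to $e_3$ and the others among $\tau_1^\varepsilon,\tau_2^\varepsilon$. Let $X=\sum_lX_l$. This is comparable to the norm of the full tensor, uniformly in $\varepsilon$. Lemma \ref{prod}(a) gives $X_0\ls\MM_k+\varepsilon X$.

Apply \eqref{rellich} to $F=\nabla^{n-1}h^{[i]}(\tau^\varepsilon,\dots,\tau^\varepsilon,e_3,\dots,e_3)$, with $l$ arguments equal to $e_3$. By \eqref{moser} and \eqref{box}, the supremum in \eqref{rellich} is at most $C_\varepsilon\MM_k^2$. The function $\ul{\p_3F}$ is a component of type $l+1$. The function $\TP\ul F$ is a component of type $l$, up to errors of size $\varepsilon X+C_\varepsilon\MM_k$. Hence $X_{l+1}\ls X_l+\varepsilon X+C_\varepsilon\MM_k$. Summing over $l$ and choosing $\varepsilon$ small gives $X\ls\MM_k$.

Now take $k=3$. We have $a=g-\ul{\p_3q}$, and $D_t^ia=-\ul{\p_3h^{[i]}}$ up to the trace of an element of $\PP_i$ for $i=1,2$. So the first derivatives of $a$ are bounded in $H^{1/2}\subset L^4$. The second derivatives are bounded in $L^2([0,T]\times\R^2)$ by what we have just proved.
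\end{proof}

\subsection{Closing the a priori estimates}

\begin{prop}\label{tame}
\begin{itemize}
\item[(i)] Under \eqref{H}, $\MM_k\le C_k(M,c_0)\|U(0)\|_k$ for every integer $k\ge3$.
\item[(ii)] Given $M_0$ and $c_0$, there are $M$ and $T_0>0$ with the following property. Every regular solution on $[0,T]$, $T\le T_0$, with $\|U(0)\|_3\le M_0$ and $a(0)\ge c_0$ satisfies $\|U\|_3\le M$ and $a\ge3c_0/4$.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: The surface.} For $I\in\{1,2,3\}^{k-1}$, the pair $(\p_Iv,\p_Iq)$ solves \eqref{lin} with sources in $\PP_{k-1}$. Lemma \ref{red} with $m=1$ yields functions $W_I$ and $r_I$, with $S\ls\|U\|_k$. For $|\alpha|=k-1$, write $\Pi^\alpha f=\sum_I\tau^{\alpha,I}\ul{\p_If}$ and set
\[
W^\alpha=\sum_I\tau^{\alpha,I}W_I,\qquad r^\alpha=\sum_I\tau^{\alpha,I}r_I,\qquad u^\alpha=\TP^\alpha\eta-r^\alpha .
\]
The coefficients $\tau^{\alpha,I}$ are bounded in $\R+H^2$, and $D_t\tau^{\alpha,I}$ is bounded in $H^{3/2}$. By \eqref{redeq} and Lemma \ref{prod}(d),
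\[
D_tu^\alpha=W^\alpha+O_1(\|U\|_k).
\]
By \eqref{redeq}, Lemma \ref{DN} and Lemma \ref{prod}(c), the following hold modulo $O_{1/2}(\fb\|U\|_k+|\ul{\nabla^kq}|_0)$:
\[
-D_tW^\alpha\equiv\sum_I\tau^{\alpha,I}G\ul{\p_Iq}\equiv G\Pi^\alpha q\equiv G(a\TP^\alpha\eta)\equiv aG\TP^\alpha\eta\equiv aGu^\alpha .
\]
Lemmas \ref{osc} and \ref{hidden} now give
\[
(|u^\alpha|_1+|W^\alpha|_{1/2})(t)\le C_0(|u^\alpha|_1+|W^\alpha|_{1/2})(0)+CT^{1/2}\MM_k .
\]
By Lemma \ref{red}, $|r^\alpha|_{3/2}+|\p_tr^\alpha|_{1/2}\ls\MM_k$. Interpolation yields $|r^\alpha(t)-r^\alpha(0)|_1\ls T^{1/2}\MM_k$.

\emph{Step 2: The enthalpy and the vorticity.} Since $h^{[k-1]}$ vanishes on $\Gamma$, \eqref{box} gives
\[
\ddt\int_{\Omega_t}\big(\ka^{-1}|h^{[k]}|^2+|\nabla h^{[k-1]}|^2\big)\ls\MM_k^2 .
\]
Also $D_t\p^\gamma\curl v\in\PP_k$ for $|\gamma|\le k-1$, and $\ddt\|U\|_0^2\ls\MM_k^2$. Therefore the energy
\[
\mathcal E_k=|\eta|_k+\sum_\alpha|W^\alpha|_{1/2}+\|h^{[k]}\|_0+\|\nabla h^{[k-1]}\|_0+\|\curl v\|_{k-1}+\|U\|_0
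\]
satisfies
\begin{equation}\label{Ek}
\mathcal E_k(t)\le C_0\,C(\|U(0)\|_3)\,\|U(0)\|_k+C(M,c_0)\,T^{1/2}\MM_k .
\end{equation}

\emph{Step 3: The full Sobolev norm.} Let $\mathcal R=\mathcal E_k+\|U\|_{k-1}^{1/2}\|U\|_k^{1/2}$. By \eqref{box}, $\Delta h^{[k-j]}-\ka^{-1}h^{[k-j+2]}\in\PP_{k-j+1}$. Apply \eqref{e2} and Lemma \ref{prod}(b) to $h^{[k-j]}$ for $j=2,\dots,k-1$, and then to $q$ with $j=k$. This gives $\|h^{[k-j]}\|_j\ls\mathcal R$ for $j<k$, and
\[
\|q\|_k+\|\dive v\|_{k-1}\ls\mathcal R .
\]
By the definition of $W^\alpha$, $|N\cdot\Pi^\alpha v-W^\alpha|_{1/2}\ls\|\dive v\|_{k-1}$. So \eqref{e1} gives $\|v\|_k\ls\mathcal R$. By interpolation,
\begin{equation}\label{coer}
\|U\|_k\le C\mathcal E_k .
\end{equation}
For $k=3$, this constant depends only on $|\eta|_3$ and $\|\nabla(v,q)\|_\infty$.

\emph{Step 4: Conclusion.} For small $T$, depending on $M,c_0,k$, (i) follows from \eqref{Ek} and \eqref{coer}. Iteration gives it for $T\le1$.

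For (ii), assume \eqref{H} as a bootstrap hypothesis. In Lagrangian coordinates, $\nabla(v,q)$ is bounded in $C^{1/2}$ and is Lipschitz in time with values in $L^2$. Hence it changes by at most $C(M)t^{1/4}$ in $L^\infty$. Also $|D_t\bar\nabla\eta|\le C(M)$. So for $T\le T_0(M,c_0)$ we have $a\ge3c_0/4$, and $\|\nabla(v,q)\|_\infty$, $|\bar\nabla\eta|_\infty$ and $C_0$ are bounded in terms of $M_0$ and $c_0$ alone. After decreasing $T_0$, \eqref{Ek} bounds $\mathcal E_3$, and in particular $|\eta|_3$, in terms of $M_0$ and $c_0$. Then \eqref{coer} gives $\|U\|_3\le C_1(M_0,c_0)$. The choice $M=2C_1+2M_0$ closes the bootstrap.
\end{proof}

\subsection{Estimates for the difference of two solutions}\label{diffsec}

Let $\varsigma\ge0$ be smooth, radial, of mass one and supported in the unit disc. Define
\[
\sE f(y)=\chi(\delta y_3)\int f(\bar y+\delta y_3z)\varsigma(z)\,dz,\qquad\Phi(y)=y+\sE\eta(y)\,e_3 .
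\]
The operator $\sE$ maps $H^\sigma(\R^2)$ to $H^{\sigma+1/2}(\R^3)$, and $|\p_3\sE f|\le C\delta|f|_{W^{1,\infty}}$. We fix $\delta\le1$ so that $|\p_3\sE\eta|\le\frac12$ for all the surfaces under consideration. Then $\Phi$ maps $\{y_3<0\}$ onto $\Omega$. We put $\hat U=((v,q)\circ\Phi,\eta)$.

For $s>5/2$, composition and inversion of $H^s$ diffeomorphisms are continuous \cite{IKT}. Hence convergence in $\XX^s$ is equivalent to convergence of $\hat U$ in $H^s$. For integers $k$, Moser's inequality gives $\|\hat U\|_k\approx\|U\|_k$, with constants depending on the Lipschitz norms.

Let $U$ be a Lipschitz solution and let $U'$ be a regular solution with $\inf a'>0$. Set
\[
[\eta]=\eta-\eta',\qquad\theta=(\sE[\eta])\circ\Phi^{-1},\qquad\Theta=\Phi'\circ\Phi^{-1}=\mathrm{Id}-\theta e_3,\qquad d(t)=\|\hat U-\hat U'\|_0 .
\]
For $f$ defined on $\Omega_t'$, let $f^\sharp=(f\circ\Theta)+\theta\,(\p_3f)\circ\Theta$. The differences $V=v-v'^\sharp$ and $Q=q-q'^\sharp$ are a version of Alinhac's good unknowns \cite{Ali}.

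\begin{lem}\label{ws}
In this lemma, constants depend only on $\|U\|_{\rm Lip}$, $\|U'\|_{\rm Lip}$ and $\inf a'$. Let $K=1+\|\nabla^2(v',q')\|_{L^6}$. Then $d\approx\|(V,Q)\|_0+|[\eta]|_0$. The pair $(V,Q)$ solves \eqref{lin} with $\|(F,f)\|_0\ls Kd$, and
\begin{equation}\label{dbc}
\ul Q=a'[\eta],\qquad D_t'[\eta]=N\cdot\ul V+O_0(d).
\end{equation}
Consequently
\begin{equation}\label{gron}
d(t)\le C\,d(0)\exp\Big(C\int_0^t\big(K+|D_t'a'|_\infty\big)\Big).
\end{equation}
For large $c$, \eqref{gron} remains true if the $L^2$ norms in $d$ carry the weight $\omega=(\rho-ct-|\bar y-\bar y_0|-|y_3|)_+$. In that case $U$ need only be defined near the support of $\omega$.
\end{lem}
\begin{proof}
Since $H^{1/2}(\R^3)\subset L^3$, we have $\|\theta\|_0+\|\theta\|_{L^3}\ls|[\eta]|_0$. This gives the equivalence of norms. For every space-time derivative $\p$,
\[
\p f^\sharp=(\p f)\circ\Theta+\theta\,\p\big((\p_3f)\circ\Theta\big).
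\]
Subtract the equations of $U'$, composed with $\Theta$, from those of $U$, and note that $h-h'\circ\Theta=Q+O(|\theta|)$. We obtain
\[
|F|+|f|\ls|V|+|Q|+|\theta|\,\big(1+|\nabla^2(v',q')|\circ\Theta\big),
\]
and H\"older's inequality gives the bound on $(F,f)$. On the surface,
\[
\ul Q=g[\eta]-[\eta]\,\ul{\p_3q'}=a'[\eta],\qquad\p_t[\eta]=(\ul v-\ul v')\cdot N-\ul{\bar v}'\cdot\bar\nabla[\eta].
\]
This gives \eqref{dbc}. Hence $\mathcal D=\int_{\Omega_t}(|V|^2+Q^2/\ka)+\int_{\R^2}a'[\eta]^2$ satisfies
\begin{equation}\label{Dt}
\ddt\mathcal D=\int_{\R^2}(D_t'a')[\eta]^2+O(Kd^2),
\end{equation}
and \eqref{gron} follows.

In the weighted case, the terms containing derivatives of $\omega$ have a favorable sign when $c$ is large. Moreover $\omega(t,y)\le\omega(t,\bar y+\delta y_3z,0)$ for $|z|\le1$. So $\omega^{1/2}|\sE[\eta]|\le\sE\big(\omega^{1/2}|_{y_3=0}\,|[\eta]|\big)$, and the bounds on $\theta$ persist.
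\end{proof}

If $U'=0$, then $\theta$ does not appear in the equations, and the weight $(\rho-ct-|\bar x-\bar x_0|)_+$ is also allowed. This gives \emph{finite speed of propagation}: a Lipschitz solution that is initially at rest in the cylinder $|\bar x-\bar x_0|<\rho$ is at rest in $|\bar x-\bar x_0|<\rho-ct$.

\begin{prop}\label{lip}
If $U$ and $U'$ are regular solutions satisfying \eqref{H}, then $d(t)\ls d(0)$.
\end{prop}
\begin{proof}
Now $K\ls1$ and $d\ls1$. Interpolating with the $H^3$ bounds gives
\[
|(\ul{\bar v}-\ul{\bar v}')\cdot\bar\nabla[\eta]|_0\ls\|\hat U-\hat U'\|_1\,|[\eta]|_{3/2}\ls d^{2/3}d^{1/2}\ls d .
\]
So we may replace $D_t'$ by $D_t$ in \eqref{dbc}, and hence in \eqref{Dt}. Apply Lemma \ref{red} with $m=0$ and put $u=[\eta]-r$. Since $|r|_{1/2}\ls d$,
\begin{equation}\label{ud}
D_tu=W+O_0(d),\qquad D_tW=-G(a'u)+O_{-1/2}(d).
\end{equation}
By Lemma \ref{hidden}, $\fa=a'$ satisfies \eqref{coef}. By Lemma \ref{DN}, $G(a'u)=a'Gu+O_{-1/2}(\fb d)$. Lemma \ref{osc} with $m=0$ therefore gives
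\begin{equation}\label{ubd}
|u|_0+|W|_{-1/2}\ls d(0)+T^{1/2}\sup d .
\end{equation}

Let $w=G^{-1}W$. Comparing \eqref{Gt} with the product rule for $\langle W,w\rangle$, we find $\ddt\langle W,w\rangle=2\langle D_tW,w\rangle+O(d^2)$. By \eqref{ud}, the quantity $\mathcal S=\int a'u^2+\langle W,w\rangle$ then satisfies
\[
\ddt\mathcal S=\int(D_ta')u^2+O(d^2).
\]
We subtract this from \eqref{Dt} and use
\[
\int|D_ta'|\,\big|[\eta]^2-u^2\big|\ls|D_ta'|_{L^4}|r|_{L^4}\,d\ls d^2 .
\]
Thus $\mathcal D(t)\le\mathcal D(0)+\mathcal S(t)+CT\sup d^2$. With \eqref{ubd}, this proves the claim for small $T$, and iteration proves it in general.
\end{proof}

\section{Construction of regular solutions}\label{constr}

\subsection{Restoring the compatibility conditions}

For a smooth state, an integer $j\ge0$ and $L\ge1$, let
\[
z_{j,L}=\frac{(x_3-\eta)^j}{j!}\,\chi\big(L(x_3-\eta)\big)\,\ul{h^{[j]}} .
\]
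The \emph{$j$-th correction} is the following operation:
\begin{equation}\label{corr}
q\mapsto q-\ka(0)^{-j/2}|N|^{-j}z_{j,L}\quad(j\text{ even}),\qquad v_3\mapsto v_3+\ka(0)^{-(j+1)/2}|N|^{1-j}z_{j,L}\quad(j\text{ odd}).
\end{equation}
If the conditions of order less than $j$ hold, then by \eqref{hj} this correction preserves them and achieves $\ul{h^{[j]}}=0$. It tends to zero in $H^j$ as $L\to\infty$. So, as in Borel's lemma, all corrections of order $j\ge k$ can be carried out successively, with a sum that is smooth and arbitrarily small in $H^k$.

The same procedure works in a smooth bounded domain, with the signed distance and the unit normal in place of $x_3-\eta$ and $e_3$. It changes nothing near boundary points around which the conditions already hold.

\begin{lem}\label{approx}
Let $s$ be as in Theorem \ref{main}, let $k>s$ be an integer, and let $U\in\XX^s$. There are $(c_n)\in\ell^2$ with $c_n\approx c_{n+1}$ and regular states $U^n$ such that
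\begin{equation}\label{env}
\|\hat U^n-\hat U\|_0\ls c_n2^{-ns},\qquad\|U^n\|_k\ls c_n2^{n(k-s)} .
\end{equation}
Along a convergent sequence in $\XX^s$, the constants can be taken uniform and the sequences $(c_n)$ convergent in $\ell^2$.
\end{lem}
\begin{proof}
Extend $(v,q)$ to $H^s(\R^3)$; for a convergent sequence, use convergent extensions. Fix $\delta_0>0$ smaller than $k-s$ and smaller than the distance from $s$ to $\frac12+\mathbb Z$. Set
\[
c_n=2^{-\delta_0n}+\sum_i2^{-\delta_0|i-n|}2^{is}\|\sP_i(v,q,\eta)\|_{L^2}.
\]
Let $S_nU=\sum_{i\le n}\sP_i(v,q,\eta)$. Only finitely many values of the integer $m$ are needed below.

Call a triple $(v,q,\eta)$ \emph{$n$-bounded} if its derivatives of order $m\ge1$ are $O(2^{n(m-1)})$ in $L^\infty$. Call it an \emph{$n$-increment} if its $H^m$ norms are $O(c_n2^{n(m-s)})$ for $m\ge0$. Since $s>5/2$, every $n$-increment is $n$-bounded, and so is $S_nU$. We claim that adding an $n$-increment to an $n$-bounded triple changes $\ul{h^{[j]}}$ by a function $\gamma$ with
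\begin{equation}\label{gam}
|\gamma|_m\ls c_n2^{n(m+j+1/2-s)} .
\end{equation}
To see this, expand $\TP^m\ul{h^{[j]}}$ by \eqref{chain} and differentiate along the segment joining the two triples. Each resulting term contains one factor of the increment. We put that factor in $L^2(\R^2)$, using $|\ul f|_0^2\ls\|f\|_0\|f\|_1$, and the other factors in $L^\infty$. This gives \eqref{gam}.

Let $\gamma_n$ be the trace of $h^{[j]}$ for the state $S_nU$. Then $\gamma_{n+1}-\gamma_n$ satisfies \eqref{gam}, and we deduce that $\gamma_n$ does too. If $m+j+\frac12>s$, we sum over the indices below $n$. If $m+j+\frac12<s$, we sum over the indices above $n$ and use that $\gamma_n\to0$, which holds because $U\in\XX^s$.

Now cut $S_nU$ off outside a ball so large that the change is an $n$-increment. Then apply the corrections $j=0,\dots,k-1$ with $L=2^n$. Inductively, the trace being removed satisfies \eqref{gam}. So each correction is an $n$-increment, and the later traces still satisfy \eqref{gam}. Finally, apply the corrections $j\ge k$ with total $H^k$ norm at most $c_n2^{-ns}$. The resulting state $U^n$ is regular and satisfies \eqref{env}, because $S_nU$ does.
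\end{proof}

\subsection{Existence of regular solutions}

We use Lindblad's theorem \cite[Theorem 1.1]{Lin}. It states that, without gravity, smooth data on a domain diffeomorphic to a ball, which are compatible to all orders and satisfy the sign condition, have a smooth solution for a short time. The change of frame
\begin{equation}\label{fall}
x\mapsto x+\tfrac12gt^2e_3,\qquad v\mapsto v+gte_3
\end{equation}
removes gravity and does not affect the compatibility conditions.

\begin{prop}\label{smooth}
A regular state with $\inf a>0$ is the datum of a unique regular solution. This solution can be continued as long as $\|U\|_3$ and $(\inf a)^{-1}$ remain bounded.
\end{prop}
\begin{proof}
Let the datum be supported in $\{|x|<R\}$, and let $\Sigma=\Gamma_0\cap\{|\bar x|\le R+3\}$. Choose a smooth domain $D\subset\Omega_0$, diffeomorphic to a ball, whose boundary contains a neighborhood of $\Sigma$ in $\Gamma_0$. Choose smooth data on $\overline D$ that agree with the given ones near $\Sigma$, such that $h>0$ in $D$ and $h$ vanishes simply on $\p D$. Make them compatible by the corrections above, which do not act near $\Sigma$ and preserve these properties of $h$. Lindblad's theorem and \eqref{fall} give a smooth solution near $\Sigma$.

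Away from the surface, we use the solution of the Cauchy problem in $\R^3$ for an extension of the datum in $C_c^\infty$ \cite{Kato}. For a short time the two solutions agree on their overlap, by the usual domain of dependence property. They therefore define a solution in the cylinder $|\bar x|<R+3$. By finite speed of propagation it is at rest for $R+1<|\bar x|<R+2$, and we extend it by zero from there.

Uniqueness follows from \eqref{gron}. If $\|U\|_3$ and $(\inf a)^{-1}$ are bounded on $[0,T^*)$, then all Sobolev norms are bounded by Proposition \ref{tame}(i). The support also stays bounded. So $U$ has a regular limit at $T^*$, from which we restart.
\end{proof}

\section{Local well-posedness}\label{lwp}

\begin{proof}[Proof of Theorem \ref{main}]
We use a standard consequence of the Littlewood--Paley decomposition. If $\|f_n\|_0\le c_n2^{-ns}$ and $\|f_n\|_k\le c_n2^{n(k-s)}$, then
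\begin{equation}\label{J}
\Big\|\sum_{i\ge n}f_i\Big\|_s^2\ls\sum_{i\ge n}c_i^2 .
\end{equation}

\emph{Existence.} Let $U_0^n$ be given by Lemma \ref{approx}. By \eqref{J}, $\hat U_0^n\to\hat U_0$ in $H^s$. So for large $n$ we have $\|U_0^n\|_3\le C(M_0)$ and $a^n(0)\ge2c_0/3$. By Propositions \ref{tame}(ii) and \ref{smooth}, the regular solutions $U^n$ exist on an interval $[0,T]$ that depends only on $M_0$ and $c_0$, and they satisfy \eqref{H} there. Propositions \ref{tame}(i) and \ref{lip} give
\[
\sup_t\|\hat U^{n+1}-\hat U^n\|_0\ls c_n2^{-ns},\qquad\sup_t\|\hat U^n\|_k\ls c_n2^{n(k-s)} .
\]
By \eqref{J}, $\hat U^n$ converges in $C([0,T];H^s)$ to a limit $\hat U$, and
\begin{equation}\label{tail}
\sup_t\|\hat U-\hat U^n\|_s^2\ls\sum_{i\ge n}c_i^2 .
\end{equation}
The equations, the compatibility conditions and \eqref{H} pass to the limit. This proves A. Proposition \ref{lip} also passes to the limit.

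\emph{Uniqueness.} It suffices to take $s=3$ and $k=4$. Splitting at frequency $2^{4n}$ gives
\[
|f|_\infty\ls\sqrt n\,|f|_1+2^{-2n}|f|_{3/2}.
\]
Take $f=D_t^na^n$, the material derivative of the Taylor coefficient of $U^n$. It satisfies $|f|_{3/2}\ls\|U^n\|_4\ls2^n$, so Lemma \ref{hidden} yields $\int_0^T|f|_\infty\,dt\ls\sqrt n$. Let $\tilde U$ be any Lipschitz solution with datum $U_0$. By \eqref{gron}, its distance to $U^n$ is at most $C2^{-3n}e^{C\sqrt n}$, which tends to zero. This proves B. The weighted form of \eqref{gron} gives a local version: a Lipschitz solution defined near a point of the surface, with the same datum there, agrees with $U$ in a cone.

\emph{Continuous dependence.} Let $U_{0,l}\to U_0$ in $\XX^s$. By Proposition \ref{lip}, $\hat U_l\to\hat U$ in $C([0,T];L^2)$. The envelopes converge in $\ell^2$, so the right side of \eqref{tail} tends to zero uniformly in $l$. For fixed $n$, the approximations $\hat U_l^n$ are bounded in $H^k$ uniformly in $l$. Hence the high frequency tails of $\hat U_l$ are small in $H^s$, uniformly in $t$ and $l$. This proves C.
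\end{proof}

\begin{proof}[Proof of Corollary \ref{bdd}]
Near a boundary point, rotate the coordinates so that $\Omega_0$ lies below a graph, and introduce the gravity $g=1$ by \eqref{fall}. Extend the graph function to a compactly supported $\eta\in H^s$. Let $\chi_1$ be a cutoff near the point, and let $\chi_2(x_3)$ be a cutoff equal to $1$ near the range of $\eta$. Put
\[
v=\chi_1v_0,\qquad q=\chi_1(h_0+x_3)+(1-\chi_1)\chi_2\eta .
\]
Then $\ul h=0$ and $\inf a>0$. Apply the corrections \eqref{corr} for $1\le j<s-\frac12$, with $(x_3-\eta)^j\chi(L(x_3-\eta))\gamma$ replaced by $(y_3^j\,\sE\gamma)\circ\Phi^{-1}$ for each boundary coefficient $\gamma$. This lifting maps $H^{s-j-1/2}$ to $H^s$ and has the same normal derivatives up to order $j$. It vanishes near the chosen point, and the corrections do not change $a$. We obtain a state in $\XX^s$ that agrees with the datum near the point and depends continuously on the datum.

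Theorem \ref{main} thus gives a solution near each boundary point, and Kato's theorem \cite{Kato} gives one in the interior. Both depend continuously on the datum in $C([0,T];H^s)$. Finitely many of these solutions cover $\overline\Omega_0$. For a short time, they agree with each other and with any other $H^s$ solution on slightly smaller neighborhoods. This follows from the local version of B near the boundary, and from the domain of dependence property in the interior. Gluing gives existence and continuous dependence. Repeating the comparison from later times gives uniqueness on the whole interval.
\end{proof}

\section{Non-existence below $H^3$}\label{illsec}

After rescaling $(t,x)$, we may assume that $g=1$. Fix $b_0\in C_c^\infty(\frac12,1)$ with $\int b_0=1$. For $\Lambda\ge1$ and $0<T\le1$, put
\[
b(t)=\Lambda T^{-1}b_0(t/T).
\]
The symbol $o(\cdot)$ refers to the limit $\mu\to\infty$ with all other parameters fixed, uniformly on $[0,T]$.

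\subsection{A focusing sound wave}

\begin{prop}\label{pump}
For large $\mu$ there is a regular solution $U'$ on $[0,T]$ with $\eta'(0)=0$ and $(v',q')(0)\in C_c^\infty(\{|\bar x|<\rho_0,\ x_3<0\})$, such that
\begin{itemize}
\item[(a)] $\|U'\|_s=o(1)$ for $s<3$, and $\|\nabla^2(v',q')\|_{L^6}=o(1)$;
\item[(b)] $|\ul{\bar v}'|_\infty=o(\mu^{-2})$, $|\bar\nabla\eta'|_\infty=o(\mu^{-1})$, and $|\p_{t,\bar x}\bar\nabla\eta'|_\infty=o(1)$;
\item[(c)] $|D_t'a'|\le C_*\Lambda/T$, and $|a'-1+4\mu^{-1}b(t)\sin2\mu t|\le C_*\Lambda T^{-1}|\bar x|+o(\mu^{-1})$.
\end{itemize}
The constants $\rho_0$ and $C_*$ depend only on $\ka$ and $b_0$.
\end{prop}
\begin{proof}
In this proof, implicit constants may depend on $\Lambda$ and $T$.

\emph{Step 1: The linear wave.} Let $\ka_0(x_3)=\ka(-x_3)$ and $\mathcal W=\p_t^2-\ka_0\Delta+\p_3$. The pair $(v^L,q^L)=(-\nabla\psi,\p_t\psi)$ solves the linearization of \eqref{wq} at rest if $\mathcal W\psi=0$ and $(\p_t^2+\p_3)\psi=0$ on $\{x_3=0\}$. We solve these equations approximately.

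Fix $\chi_1\in C_c^\infty(\R^2)$ with integral one, supported where $|p|^2<\frac12\inf\ka^{-1}$. Let
\[
S(x_3,p)=\int_0^{x_3}(\ka_0^{-1}-|p|^2)^{1/2},\qquad\psi=\mu^{-3}\operatorname{Re}\sum_\pm\int e^{2i\mu(t+p\cdot\bar x\pm S)}(A_0^\pm+\mu^{-1}A_1^\pm)(t,x_3,p)\,dp .
\]
With $\mathcal T^\pm=2\p_t\mp2\ka_0\p_3S\,\p_3\mp\ka_0\p_3^2S\pm\p_3S$, the amplitudes are the solutions of
\[
\mathcal T^\pm A_0^\pm=0,\qquad2i\,\mathcal T^\pm A_1^\pm=-\mathcal WA_0^\pm
\]
with the following values on $\{x_3=0\}$:
\[
A_0^\pm=\pm\frac{i\,b(t)\chi_1(p)}{2\p_3S},\qquad A_1^+=0,\qquad A_1^-=i\,\p_3S\,A_0^+ .
\]
They are supported on characteristics that cross $\{x_3=0\}$ at times in $(T/2,T)$. So for $0\le t\le T$ they vanish for large $|x_3|$, and at $t=0$ they vanish near $x_3=0$. Also $|A_0^\pm|\le C_*\Lambda/T$. We cut $\psi$ off for $|\bar x|\ge\rho_0$, with $\rho_0$ large. Integration by parts in $p$ shows that this causes errors $O(\mu^{-\infty})$.

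By the triangle inequality and Plancherel's theorem in $\bar x$, every space-time derivative of order $n$ satisfies
\begin{equation}\label{Lb}
\|\p^n(v^L,q^L)\|_{L^\infty(\R^3)}\ls\mu^{n-2},\qquad\sup_{x_3}|\p^n(v^L,q^L)|_0\ls\mu^{n-3}.
\end{equation}
For $n=2$ and large $\mu$, the first bound is at most $C_*\Lambda/T$. The transport equations give $\|\mathcal W\psi\|_{L^2(\R^3)}\ls\mu^{-5}$. The boundary values cancel the leading terms on $\{x_3=0\}$, so that there
\begin{equation}\label{Lb2}
|q^L|_0+|\p_tq^L-v_3^L|_0\ls\mu^{-4},\qquad|\bar v^L|_\infty\ls\mu^{-3},\qquad\p_3q^L(t,0)=4\mu^{-1}b(t)\sin2\mu t+O(\mu^{-2}).
\end{equation}

\emph{Step 2: The nonlinear wave.} Let $U'$ be the regular solution with datum $(v^L(0),q^L(0),0)$. By \eqref{Lb}, there is $M$ independent of $\mu$ with $\|(v^L,q^L)\|_{H^3(\R^3)}\le M-1$. Consider an interval on which $\|U'\|_3\le M$ and $a'\ge\frac12$. Proposition \ref{tame}(i), Proposition \ref{lip} applied to $U'$ and $0$, and interpolation give $\|U'\|_k\ls\mu^{k-3}$ for all $k\ge0$.

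Put $V=v'-v^L$ and $Q=q'-q^L$ in $\Omega_t'$. Since $\|(v',q')\|_0\|\nabla(v^L,q^L)\|_\infty\ls\mu^{-4}$, they solve \eqref{lin} for the flow $U'$, with $\|(F,f)\|_0\ls\mu^{-4}+\|(V,Q)\|_0$. On the surface, $\ul Q=\eta'-q^L(t,\bar x,\eta')$. By \eqref{Lb} and \eqref{Lb2}, it follows that $|\eta'|_0\ls|\ul Q|_0+\mu^{-4}$. With $a^L=1-\ul{\p_3q^L}$, we compute
\[
\p_t\ul Q-a^LN'\cdot\ul V=\ul{v_3^L-\p_tq^L}-\ul{\p_3q^L}\,N'\cdot\ul{v^L}-\bar\nabla\eta'\cdot\ul{\bar v^L}=O_0(\mu^{-4}+|\ul Q|_0).
\]
Here we moved each trace to $\{x_3=0\}$ by the mean value theorem, and used $|\bar\nabla\eta'|_0\ls\mu^{-2}$. We also have $a^L=1+o(1)$ and $|\p_ta^L|\ls1$. Gronwall's inequality for $\int(|V|^2+Q^2/\ka)+\int\ul Q^2/a^L$ therefore gives
\[
\|(V,Q)\|_0+|\eta'|_0\ls\mu^{-4}.
\]
Interpolating with the $H^{40}$ bound, we get $\|(V,Q)\|_\sigma+|\eta'|_\sigma\ls\mu^{\sigma-3.9}$ for $\sigma\le4$. By Sobolev embedding,
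\begin{equation}\label{err}
\|\nabla^n(V,Q)\|_\infty\ls\mu^{n-2.3},\qquad|\bar\nabla^n\eta'|_\infty\ls\mu^{n-2.8},\qquad n\le2 .
\end{equation}
In particular $\|U'\|_3\le M-\frac12$ and $a'\ge\frac34$ for large $\mu$. By Proposition \ref{smooth}, the solution exists and obeys these bounds on all of $[0,T]$. Properties (a)--(c) follow from \eqref{Lb}--\eqref{err} and the equations. For the $L^6$ bound, interpolate between $L^2$ and $L^\infty$.
\end{proof}

\subsection{Amplification of a surface wave}

\begin{prop}\label{amp}
Let $5/2<s<3$, $0<\epsilon\le1$, $R\ge1$ and $T_1>0$. There is a datum $U_0$ with $\eta_0=0$, $(v_0,q_0)\in C_c^\infty(\{|\bar x|<\rho_0,\ x_3<0\})$ and $\|U_0\|_s\le C_s\epsilon$, for which no Lipschitz solution on $[0,T_1]$ satisfies $\|U\|_{\rm Lip}+\sup_t|\eta|_s\le R$.
\end{prop}
\begin{proof}
Define $\Lambda$ by $\epsilon e^\Lambda=R+3$. We will choose $T\le T_1$ small, and then $\mu$ large. Implicit constants may depend on $s,\epsilon,R$, but \emph{not on $T$ or $\mu$}. Set
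\[
\lambda=\mu^2,\qquad\ell=T^{1/2}/\mu,\qquad\varphi_0(\bar x)=\ell^{-1}\chi_0(\bar x/\ell)e^{i\lambda x_1},
\]
where $\chi_0$ is real, smooth, supported in the unit disc, and $|\chi_0|_0=1$. Choose $\vartheta\in C_c^\infty(-2,-1)$ with $\int\vartheta(z)e^z\,dz=2$. Let $U'$ be given by Proposition \ref{pump}. We obtain $U_0$ from $U'(0)$ by adding the velocity
\[
\epsilon\lambda^{-s}\mu\,\vartheta(\lambda x_3)\operatorname{Re}\varphi_0(\bar x)\,e_3 .
\]
For large $\mu$, this field has $L^2$ norm $\ls\lambda^{-s}$ and $H^s$ norm at most $C_s\epsilon$. Suppose that a solution $U$ as in the statement exists.

\emph{Step 1: Size of the difference.} We use the notation of Lemma \ref{ws}. Since $\int_0^T|D_t'a'|_\infty\le C_*\Lambda$ and $K\le2$, that lemma gives
\[
d+\|(F,f)\|_0\ls\lambda^{-s}.
\]
Interpolate this with the $H^s$ bound for $[\eta]$ and with the Lipschitz bound for $v-v'\circ\Theta$. Since $s>5/2$,
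\begin{equation}\label{small}
\begin{gathered}
|[\eta]|_1\ls\lambda^{1-s},\qquad\lambda|[\eta]|_\infty+|\bar\nabla[\eta]|_\infty\ls\lambda^{2-s}=o(\mu^{-1}),\\
\|v-v'\circ\Theta\|_\infty\ls\lambda^{-2s/5}=o(\lambda^{-1}).
\end{gathered}
\end{equation}

\emph{Step 2: Test functions.} Put $z=x_3-\eta'$ and
\[
\varphi=\varphi_0(\bar x)e^{\lambda z},\qquad X=i\mu^{-1}(\p_3\varphi,0,-\p_1\varphi).
\]
On $\Omega_t$ we have $\lambda z\le1$. Hence $\|\varphi\|_0\ls\mu^{-1}$ and $\|X\|_0\ls1$. Also $\dive X=0$, $\ul\varphi=\varphi_0e^{\lambda[\eta]}$, and $N\cdot\ul X=-i\mu^{-1}\TP_1\ul\varphi$. By \eqref{small}, Proposition \ref{pump}(b) and $(\mu\ell)^{-1}=T^{-1/2}$,
\begin{equation}\label{test}
\|\nabla\varphi-\mu X\|_0+|N\cdot\ul X-\mu\varphi_0|_0\ls T^{-1/2}.
\end{equation}
Next, $D_tz=(v-\ul v')\cdot N'$. By \eqref{small} and Proposition \ref{pump}(a),(b), we have $|\bar v|+|D_tz|\ls\lambda^{-1}+|z|$. Each derivative of $\varphi$ or $X$ in the variables $(\bar x,z)$ costs at most a factor $C\lambda$, and $D_t\TP_1\eta'=o(1)$. Therefore $\|D_t\varphi\|_0+\|D_tX\|_0\ls1$.

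\emph{Step 3: Mathieu's equation.} Define
\[
\mathsf x(t)=\int_{\R^2}\frac{e^{\lambda[\eta]}-1}{\lambda}\,\varphi_0+\int_{\Omega_t}\frac{Q\varphi}{\ka},\qquad\mathsf y(t)=\int_{\Omega_t}V\cdot X .
\]
Then $|\mathsf x|+|\mathsf y|\ls\lambda^{-s}$, and by \eqref{small}
\begin{equation}\label{xeta}
\mathsf x=\int_{\R^2}[\eta]\varphi_0+O(\mu^{-1}\lambda^{-s}).
\end{equation}
Since $|\ul{\bar v}'|_\infty|[\eta]|_1\ls\lambda^{-s}$, \eqref{dbc} gives $\p_t[\eta]=N\cdot\ul V+O_0(\lambda^{-s})$. We differentiate $\mathsf x$ and $\mathsf y$, use \eqref{lin}, and integrate by parts. In the derivative of $\mathsf x$ the two boundary terms $\int\ul\varphi\,N\cdot\ul V$ cancel. We find
\[
\frac{d\mathsf x}{dt}=\int_{\Omega_t}V\cdot\nabla\varphi+O(\lambda^{-s}),\qquad\frac{d\mathsf y}{dt}=-\int_{\R^2}a'[\eta]\,N\cdot\ul X+O(\lambda^{-s}).
\]
On the support of $\varphi_0$, Proposition \ref{pump}(c) gives $\mu a'=\mu-4b\sin2\mu t+O(T^{-1/2})$. With \eqref{test} and \eqref{xeta}, we obtain
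\[
\frac{d\mathsf x}{dt}=\mu\mathsf y+O(T^{-1/2}\lambda^{-s}),\qquad\frac{d\mathsf y}{dt}=-\mu\mathsf x+4b(t)\sin(2\mu t)\,\mathsf x+O(T^{-1/2}\lambda^{-s}).
\]
Initially, $\mathsf x(0)=0$ and $\mathsf y(0)=(\epsilon+o(1))\lambda^{-s}$.

\emph{Step 4: Averaging.} Let $A=\mathsf x\cos\mu t-\mathsf y\sin\mu t$ and $B=\mathsf x\sin\mu t+\mathsf y\cos\mu t$. The terms of size $\mu$ cancel in their derivatives, which are thus bounded by $C(T)\lambda^{-s}$. More precisely,
\[
\frac{dB}{dt}=bB+b\big(A(2\sin2\mu t+\sin4\mu t)-B\cos4\mu t\big)+O(T^{-1/2}\lambda^{-s}).
\]
Multiply by $\exp(-\int_0^tb)$ and integrate. After an integration by parts, the oscillating terms contribute $o(\lambda^{-s})$. For large $\mu$ we can choose $t_*\le T$ to the right of the support of $b$, with $\sin\mu t_*=1$. Then
\[
\lambda^s\mathsf x(t_*)=\lambda^sB(t_*)=\epsilon e^\Lambda+O(T^{1/2})+o(1).
\]
Since $\lambda\ell$ grows like $\mu$, we have $|\varphi_0|_{-s}=(1+o(1))\lambda^{-s}$. By \eqref{xeta} and $|\eta'|_s=o(1)$,
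\[
|\eta(t_*)|_s\ge R+3-CT^{1/2}-o(1).
\]
Choosing $T$ with $CT^{1/2}\le1$, and then $\mu$ large, we contradict $|\eta|_s\le R$.
\end{proof}

\subsection{Proof of Theorem \ref{ill}}

We superpose distant copies of these data, as Bourgain and Li do for the incompressible equations \cite{BL}. Let $U_{0,n}$ be given by Proposition \ref{amp} with $R=n$, $T_1=1/n$ and $\|U_{0,n}\|_s\le2^{-n}\epsilon$. Translate $U_{0,n}$ by $n(2\rho_0+10)e_1$, and let $U_0=\sum_{n\ge1}U_{0,n}$. The sum is locally finite, so $U_0$ is smooth and vanishes near the surface. Also $\|U_0\|_s\le\epsilon$.

Suppose that $U$ is a Lipschitz solution with this datum and that $\eta\in L^\infty(0,T;H^s)$. By finite speed of propagation, there is $T'>0$, independent of $n$, with the following property. Up to time $T'$, the liquid is at rest at horizontal distances between $\rho_0+1$ and $\rho_0+2$ from the $n$-th center.

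Multiply $U$ by a smooth cutoff in $\bar x$ that passes from $1$ to $0$ in this annulus. The result is a Lipschitz solution on $[0,T']$ with datum $U_{0,n}$. Its Lipschitz norm and the $H^s$ norm of its surface are bounded independently of $n$. For large $n$ this contradicts the choice of $U_{0,n}$. \qed

\begin{thebibliography}{99}
\bibitem{ABZ} T.~Alazard, N.~Burq, C.~Zuily, On the Cauchy problem for gravity water waves, \emph{Invent. Math.} 198 (2014), 71--163.
\bibitem{Ali} S.~Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, \emph{Comm. Partial Differential Equations} 14 (1989), 173--230.
\bibitem{BCD} H.~Bahouri, J.-Y.~Chemin, R.~Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.
\bibitem{BU} T.~B.~Benjamin, F.~Ursell, The stability of the plane free surface of a liquid in vertical periodic motion, \emph{Proc. Roy. Soc. London Ser. A} 225 (1954), 505--515.
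\bibitem{BL} J.~Bourgain, D.~Li, Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces, \emph{Invent. Math.} 201 (2015), 97--157.
\bibitem{CL} D.~Christodoulou, H.~Lindblad, On the motion of the free surface of a liquid, \emph{Comm. Pure Appl. Math.} 53 (2000), 1536--1602.
\bibitem{CDS} F.~Colombini, E.~De Giorgi, S.~Spagnolo, Sur les \'equations hyperboliques avec des coefficients qui ne d\'ependent que du temps, \emph{Ann. Scuola Norm. Sup. Pisa} 6 (1979), 511--559.
\bibitem{CHS} D.~Coutand, J.~Hole, S.~Shkoller, Well-posedness of the free-boundary compressible 3-D Euler equations with surface tension and the zero surface tension limit, \emph{SIAM J. Math. Anal.} 45 (2013), 3690--3767.
\bibitem{GLL} D.~Ginsberg, H.~Lindblad, C.~Luo, Local well-posedness for the motion of a compressible, self-gravitating liquid with free surface boundary, \emph{Arch. Ration. Mech. Anal.} 236 (2020), 603--733.
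\bibitem{IPTT} M.~Ifrim, B.~Pineau, D.~Tataru, M.~A.~Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations, arXiv:2309.05625.
\bibitem{IKT} H.~Inci, T.~Kappeler, P.~Topalov, On the regularity of the composition of diffeomorphisms, \emph{Mem. Amer. Math. Soc.} 226 (2013).
\bibitem{Kato} T.~Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975), 181--205.
\bibitem{LLT} I.~Lasiecka, J.-L.~Lions, R.~Triggiani, Non homogeneous boundary value problems for second order hyperbolic operators, \emph{J. Math. Pures Appl.} 65 (1986), 149--192.
\bibitem{Lin} H.~Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, \emph{Comm. Math. Phys.} 260 (2005), 319--392.
\bibitem{Luo} C.~Luo, On the motion of a compressible gravity water wave with vorticity, \emph{Ann. PDE} 4 (2018); arXiv:1701.03987.
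\bibitem{LZ} C.~Luo, J.~Zhang, Local well-posedness for the motion of a compressible gravity water wave with vorticity, \emph{J. Differential Equations} 332 (2022), 333--403.
\bibitem{LR} T.~Luo, R.~Zhang, Hadamard local well-posedness for compressible liquids with a free surface, arXiv:2609.40163.
\bibitem{MSW} S.~Miao, S.~Shahshahani, S.~Wu, Well-posedness of free boundary hard phase fluids in Minkowski background and their Newtonian limit, \emph{Camb. J. Math.} 9 (2021), 269--350.
\bibitem{Tar} S.~Tarama, Energy estimate for wave equations with coefficients in some Besov type class, \emph{Electron. J. Differential Equations} 2007, No.~85.
\bibitem{Tra} Y.~Trakhinin, Local existence for the free boundary problem for nonrelativistic and relativistic compressible Euler equations with a vacuum boundary condition, \emph{Comm. Pure Appl. Math.} 62 (2009), 1551--1594.
\bibitem{WZZZ} C.~Wang, Z.~Zhang, W.~Zhao, Y.~Zheng, Local well-posedness and break-down criterion of the incompressible Euler equations with free boundary, \emph{Mem. Amer. Math. Soc.} 270 (2021).
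\end{thebibliography}
\end{document}
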